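\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[top=3.5cm,bottom=3.5cm,left=3cm,right=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Dir}{\mathsf{D}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\spt}{\operatorname{spt}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

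\begin{document}

\title[Minimal varieties without junctions]{Minimal varieties without junctions from the abelian Higgs model, in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study critical points of the self-dual Yang--Mills--Higgs energies
$$E_\epsilon(u,\nabla)=\int_M\Big(|\nabla u|^2+\epsilon^2|F_\nabla|^2+\frac{1}{4\epsilon^2}(1-|u|^2)^2\Big)$$
with bounded energy and bounded Morse index, on a closed manifold of any dimension $n\ge4$. We prove that the stationary $(n-2)$-varifold on which they concentrate has no junctions: when half-planes meet along an $(n-3)$-dimensional axis in a tangent cone, each continues straight across the axis with the same multiplicity. It follows that, outside a set of dimension at most $n-5$, the varifold has a tangent cone which is a sum of planes. By min-max, every closed oriented manifold carries a nontrivial varifold with these properties.

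In codimension two, stability gives no $L^2$ bound on the curvature. We use instead an identity relating the second variation to a Dirac operator.
\end{abstract}

\maketitle

\section{Introduction}

The Allen--Cahn construction of minimal hypersurfaces \cite{Gua} rests on two asymptotic results. Hutchinson and Tonegawa \cite{HT} proved that solutions with bounded energy concentrate on a stationary integral varifold. Tonegawa and Wickramasekera \cite{TW} then showed that, for stable solutions, this varifold cannot consist locally of three or more sheets meeting along a common boundary. The second result supplies the structural hypothesis of Wickramasekera's regularity theory \cite{Wic}.

In codimension two, the first result has a counterpart due to Pigati and Stern \cite{PS}. Let $L\to M^n$ be a Hermitian line bundle over a closed, connected, oriented Riemannian manifold. For a section $u$ and a metric connection $\nabla$, set
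\begin{equation}
E_\epsilon(u,\nabla):=\int_M\Big(|\nabla u|^2+\epsilon^2|F_\nabla|^2+\frac{1}{4\epsilon^2}(1-|u|^2)^2\Big).
\end{equation}
They proved that the energy measures of critical points with bounded energy subconverge, as $\epsilon\to0$, to $2\pi\|V\|$ for a stationary integral $(n-2)$-varifold $V$. They also asked what more can be said about $V$ when the Morse index stays bounded.

The argument of \cite{TW} starts from an $L^2$ bound on the second fundamental form. No such bound holds here. Holomorphic vortices \cite{Brad} minimize the energy, and their zero sets are complex hypersurfaces, whose total curvature is not locally controlled by their area. Nor is it enough to pass stability to the limit. For instance, take the four rays from the center of a regular tetrahedron to its vertices, times $\R^{n-3}$. This cone is stationary, can be oriented as a cycle, and has nonnegative second variation under ambient deformations.

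Progress on the question has come in low dimensions. Badran \cite{Bad} proved that stable entire solutions in $\R^4$ with quadratic energy growth are holomorphic, in analogy with Micallef's theorem \cite{Mic}. Badran, Guaraco and Halavati \cite{BGH} proved that stable solutions on three-manifolds concentrate on immersed closed geodesics, by estimating the bending of the magnetic field lines. In general dimension, minimizers concentrate on area-minimizing cycles \cite{PPS}, and there are Allard-type theorems near a plane of multiplicity one \cite{DHP,NW}. A recent preprint \cite{OAI} shows that the singular set of any stationary integral varifold in Euclidean space has codimension at least one, which leaves room for cones like the one above.

We prove a codimension-two version of the structural theorem of \cite{TW}, in all dimensions and at all multiplicities. A \emph{blow-up limit} of $V$ is a varifold limit of dilations of $V$ by factors $r_k^{-1}\to\infty$ about points $p_k\in M$. Tangent cones and iterated tangent cones are examples. A \emph{junction} is a sum of $(n-2)$-dimensional half-planes with common boundary which is not a sum of planes.

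\begin{thm}\label{main}
Let $n\ge4$, and let $(u_\epsilon,\nabla_\epsilon)$ be a sequence of critical points of $E_\epsilon$ on $L\to M^n$, with $\epsilon\to0$ and
$$E_\epsilon(u_\epsilon,\nabla_\epsilon)\le\Lambda,\qquad \operatorname{ind}(u_\epsilon,\nabla_\epsilon)\le I,$$
whose energy concentrates on the varifold $V$. Then:
\begin{enumerate}
\item[(i)] no blow-up limit of $V$ is a junction;
\item[(ii)] every blow-up limit which is a cone, invariant under translations along an $(n-4)$-dimensional subspace, is a finite sum of $(n-2)$-planes with integer multiplicities;
\item[(iii)] at each point of $\spt\|V\|$ outside a countably $(n-5)$-rectifiable set, $V$ has a tangent cone which is such a sum of planes.
\end{enumerate}
\end{thm}

Planes crossing along an $(n-3)$-dimensional axis cannot be excluded: crossings already occur for stable solutions when $n=3$ \cite{BGH}, and hence on products with a flat torus.

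The identity behind Theorem \ref{main} also describes stable solutions at scale $\epsilon$. Call an entire solution of the equations with $\epsilon=1$ a \emph{holomorphic vortex} if, for some orthogonal splitting $\R^n=\C^l\times\R^{n-2l}$, it is the pullback of a solution of Bradlow's first order equations on $\C^l$. The next result says that stable solutions look like holomorphic vortices outside a set of codimension four. It is a quantitative, higher-dimensional form of Badran's theorem.

\begin{thm}\label{holo}
Let $n\ge3$. Given $\eta,\Lambda>0$, there are $\epsilon_0,r_0,C>0$ with the following property. Suppose that $\epsilon\le\epsilon_0$, that $\epsilon\le r\le r_0$, and that $(u,\nabla)$ is a critical point with $E_\epsilon\le\Lambda$ which is stable in $B_{4r}(p)$. Then, for all $x\in B_r(p)$ outside a set of volume at most $C\epsilon^4r^{n-4}$, the dilation of $(u,\nabla)$ by $\epsilon^{-1}$ about $x$ is, up to gauge, $\eta$-close in $C^1(B_{1/\eta})$ to a holomorphic vortex.
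\end{thm}

Combining Theorem \ref{main} with the min-max construction of \cite{PS}, we obtain the following refinement, in codimension two, of Almgren's existence theorem \cite{Alm}.

\begin{thm}\label{exist}
Every closed oriented Riemannian manifold of dimension $n\ge4$ carries a nonzero stationary integral $(n-2)$-varifold satisfying (i)--(iii).
\end{thm}

\begin{remark}
These results fall short of a full regularity theory. We do not prove that $V$ is smooth near a point whose tangent cone is a multiple plane or a union of planes, nor that tangent cones are unique. That would require a codimension-two substitute for \cite{Wic} which allows branch points.
\end{remark}

Let us describe the proof of Theorem \ref{main}. To a solution we attach a self-adjoint Dirac operator $\cD$, and we show that the components of a spinor $\Psi$ yield variations whose total second variation is at most $\|\cD\Psi\|^2$. Each constant spinor produces an explicit solution of $\cD\Psi=0$, up to curvature terms. Near a union of half-planes with directions $P_j$, we ask whether we may use a different constant spinor on each half-plane and still keep $\cD\Psi$ bounded. We prove by duality that the set of such choices is preserved by multiplication with certain quadratic expressions in the $P_j$. Iterating, and using conservation of the Dirac current, we get
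$$\sum_jm_jF(P_j)=0\quad\text{for every odd polynomial }F,$$
where the $m_j$ are the multiplicities. Stationarity gives this only for linear $F$.

Several ingredients have precedents. The operator $\cD$ is of Jackiw--Rossi type \cite{JR}. In the supersymmetric extension of the model it governs the fermions, and the explicit solutions are those generated by supersymmetry \cite{DDT}. Its comparison with the second variation is modeled on the mass formula of \cite{FGP}. Testing stability on variations rotated by a complex structure goes back at least to \cite{LS,BL,Mic}, and was applied to $E_\epsilon$ in \cite{Che,Bad}. From \cite{Bad,BGH} we take the use of the gauge-fixing term, and from \cite{BGH} the final reduction to odd test functions. For spinors in the study of stable surfaces in $\R^3$, see \cite{Str}.

\subsection{Organization of the paper}
Section \ref{secvar} reduces stability to the positivity of a nonlocal operator on sections of $L$. Section \ref{dirac} introduces $\cD$ and proves the two main identities. Section \ref{junc}, the core of the paper, rules out junctions for stable solutions. Theorems \ref{main} and \ref{holo} are deduced in Section \ref{proofs}, and Theorem \ref{exist} in Section \ref{minmax}.

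\section{The second variation}\label{secvar}

\subsection{Conventions and known estimates}
Embed $M$ isometrically in some $\R^d$, and let $(u,\nabla)$ be critical with $E_\epsilon\le\Lambda$ and $\epsilon$ small. In Sections \ref{secvar}--\ref{junc} we dilate by $\epsilon^{-1}$ and keep the name $M$. The pair is then critical for $E_1$, the second fundamental form of $M$ is $O(\epsilon)$, and its derivative is $O(\epsilon^2)$. We place the origin at a point of $M$. Balls in $M$ are intersections with Euclidean balls. Unless we say otherwise, constants depend only on the original manifold and on $\Lambda$.

Let $\pi$ be the projection onto $TM$. For $\tau\in\R^d$ we write
$$x_\tau:=x\cdot\tau,\qquad\partial_\tau:=\partial_{\pi\tau},\qquad u_\tau:=\nabla_{\pi\tau}u.$$
Greek indices refer to the standard basis of $\R^d$, the indices $a,b$ to an orthonormal frame of $TM$, and repeated indices are summed. We write $\bar uv$ for the pointwise Hermitian product of sections. The symbols $\ang{\cdot,\cdot}$ and $\|\cdot\|$ denote the complex $L^2$ product, linear in the first slot, and its norm. Scalar operators act on vector-valued functions componentwise.

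Write $F_\nabla=-i\omega$, $h:=\frac12(1-|u|^2)$ and $e:=|\nabla u|^2+|\omega|^2+h^2$. By \cite[Sections 2--3]{PS},
\begin{equation}\label{EL}
\nabla^*\nabla u=hu,\qquad d^*\omega=\Im(\bar u\nabla u),
\end{equation}
\begin{equation}\label{Lh}
(-\Delta+|u|^2)h=|\nabla u|^2,\qquad(\Delta_H+|u|^2)\omega=\psi,\qquad \psi_{ab}:=2\Im(\bar u_au_b).
\end{equation}
From \cite[Theorem 4.3, Proposition 5.1 and the Appendix]{PS} we have
\begin{equation}\label{ptwise}
|u|\le1,\qquad|\omega|+|D\omega|+|\nabla^2u|\le C,\qquad|\nabla u|\le Ch+C\epsilon^2,
\end{equation}
\begin{equation}\label{mono}
\rho^{2-n}\int_{B_\rho(x)}e\le Cr^{2-n}\int_{B_r(x)}e+C\epsilon r\le C'\qquad(0<\rho\le r\le\epsilon^{-1}).
\end{equation}
The first equation in \eqref{Lh} reads $h=\Delta h+2h^2+|\nabla u|^2$. Integrating it against a cutoff gives $\int_{B_r}h\le Cr^{n-2}$, and therefore
\begin{equation}\label{L1}
\int_{B_r(x)}|\nabla u|\le Cr^{n-2}\qquad(r\le\epsilon^{-1}).
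\end{equation}

\subsection{The screened Green's function}
Set $\cL:=-\Delta+|u|^2$ and $G:=\cL^{-1}$. The kernel $G(x,y)$ is symmetric. Comparison with $-\Delta+1$ shows that $G(x,y)\ge c(\rho)>0$ when $|x-y|\le\rho$.

\begin{lem}\label{green}
We have $\int G(x,y)\exp(c|x-y|)\,dy\le C$, and $G$ is uniformly bounded from $L^\infty$ to $C^1$ and from $H^{-1}$ to $H^1$.

Suppose moreover that $\epsilon\to0$ and that, around some base points, the solutions converge locally to an entire solution. If $f_k$ are uniformly bounded and converge locally uniformly to $f$, then $Gf_k$ converges in $C^1_{loc}$ to the unique bounded solution of $\cL w=f$ on $\R^n$.
\end{lem}

\begin{proof}
By \eqref{mono} there is a fixed $\rho$ such that $|u|^2\ge\frac12$ on at least half of each ball $B_\rho(x)$. Let $G_0$ be the Dirichlet Green's function of $\cL$ on $B_{2\rho}(x)$ with pole at $x$. Then $\int G_0|u|^2\ge c$ and $\int G_0\le C$. If $\cL w\le A$ for a constant $A\ge0$, and $m:=\sup w\in[0,\infty)$, then $\cL(m-w)\ge m|u|^2-A$. Hence $m-w(x)\ge cm-CA$ for every $x$, and so $m\le CA$. This gives the $L^\infty$ bound, and the $C^1$ bound follows by local estimates. On $\R^n$ the same argument gives uniqueness, hence the convergence statement.

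For small $c$, the function $w(y):=\exp\big(c\sqrt{1+|y-x|^2}\big)$ satisfies $\cL(w\,G1)\ge w/2$. Thus $Gw\le Cw$, which is the exponential bound. By Schur's test $G$ is bounded on $L^2$, so $\cL$ is uniformly coercive on $H^1$.
\end{proof}

For a function $f$, the commutator
\begin{equation}\label{comm}
[G,f]=G(2\,df\cdot d+\Delta f)G
\end{equation}
has kernel $G(x,y)(f(y)-f(x))$. Since $(2\,df\cdot d+\Delta f)w=df\cdot dw+\operatorname{div}(w\,df)$, its norm from $L^2$ to $H^1$ is at most $C\operatorname{Lip}(f)$.

\subsection{Eliminating the connection}
For a section $v$ of $L$, define
$$Hv:=\nabla^*\nabla v+(|u|^2-h)v,\qquad Jv:=Hv-2u_\alpha G(\bar u_\alpha v),\qquad Q(v):=\ang{Jv,v}.$$
We also need an operator $\fg$ from sections to functions, and its adjoint:
$$\fg v:=\bar uv-2\partial_\alpha^*G(\bar u_\alpha v),\qquad\fg^*f=uf-2u_\alpha G(\partial_\alpha f).$$

\begin{lem}\label{stab}
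Let $1\le R\le\epsilon^{-1}$, and suppose that $(u,\nabla)$ is stable in $B_{2R}$. There is a constant $C_0$ such that every $v\in H^1$ supported in $B_R$ satisfies
\begin{equation}\label{bracket}
[v]^2:=R^2Q(v)+C_0\|v\|^2\ge\|v\|^2+\tfrac14R^2\|\fg v\|^2.
\end{equation}
\end{lem}

\begin{proof}
For a real one-form $A$, the coefficient of $t^2$ in $E_1(u+tv,\nabla-itA)$ is
$$q(v,A)=\int|\nabla v-iAu|^2+2A\cdot\Im(v\overline{\nabla u})+|dA|^2+(\Re\bar uv)^2-h|v|^2.$$
Integration by parts gives, as in \cite{Bad},
$$q(v,A)+\|d^*A+\Im\bar uv\|^2=\ang{Hv,v}+\int|dA|^2+|d^*A|^2+|u|^2|A|^2+4A\cdot\Im(v\overline{\nabla u}).$$
Now let $A$ be a complex one-form supported in $B_{2R}$. Apply stability to $(v,\Im A)$ and to $(iv,\Re A)$, and add. By the Bochner formula,
$$\|d^*A+\bar uv\|^2\le2\ang{Hv,v}+\ang{\cL A_\alpha,A_\alpha}+4\Re\ang{A_\alpha,\bar u_\alpha v}+C\epsilon^2\|A\|^2.$$
Among all $\C^d$-valued functions, the sum of the first three terms on the right is minimized by $\tilde A_\alpha:=-2G(\bar u_\alpha v)$. That sum equals
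$$2Q(v)+\ang{\cL(A-\tilde A),A-\tilde A}.$$
Take $A:=\beta\pi\tilde A$, where $\beta$ is a cutoff between $B_R$ and $B_{2R}$. The matrix $\beta\pi$ has Lipschitz constant $O(R^{-1})$ and fixes $v\overline{\nabla u}$. Hence $\|A-\tilde A\|_{H^1}\le CR^{-1}\|v\|$, by \eqref{comm}. As $d^*A=\partial^*_\alpha A_\alpha$, the claim follows.
\end{proof}

Set $\xi:=x/R$. A function $f$ on $\R^d$ will act on fields over $M$ as multiplication by $f(\xi)$, and $f_\alpha$, $f_{\alpha\beta}$ denote its Euclidean derivatives. For unit vectors $\tau,\tau'$ define
$$W_\tau:=R[J,x_\tau],\qquad W_{\tau\tau'}:=\tfrac12[[J,x_\tau],x_{\tau'}]=-\pi\tau\cdot\tau'-u_\alpha[[G,x_\tau],x_{\tau'}]\bar u_\alpha.$$
The operators $W_{\tau\tau'}$ are uniformly bounded on $L^2$. The chain rule, and Taylor's formula in the kernel of $[G,f]$, give
\begin{equation}\label{taylor}
R^2[J,f]=f_\alpha W_\alpha+f_{\alpha\beta}W_{\alpha\beta}+O(R^{-1}\|D^3f\|_\infty),
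\end{equation}
where the error is measured in the operator norm on $L^2$. The $W_\tau$ carry a large factor $R$, but stability controls them.

\begin{lem}\label{wron}
In the setting of Lemma \ref{stab}, for $v,v'$ supported in $B_R$ and every $t>0$,
$$|\ang{W_\tau v,v'}|\le C\,(t\|v\|+[v])\,(\|v'\|+t^{-1}[v']).$$
\end{lem}

\begin{proof}
Expanding the exponential in the kernel of $G$, we find
$$0\le[\exp(\pm it\xi\cdot\tau)v]^2=[v]^2\pm it\ang{W_\tau v,v}+O(t^2)\|v\|^2.$$
So the Hermitian form of $itW_\tau$ is dominated in absolute value by the positive form $[v]^2+Ct^2\|v\|^2$. Polarizing gives the claim.
\end{proof}

\section{A Dirac operator and two identities}\label{dirac}

On $\Sigma:=\Lambda^*\C^d$, let $\gamma(\tau):=\tau\wedge\cdot+\iota_\tau$ for $\tau\in\R^d$. These are constant Hermitian matrices with
$$\gamma(\tau)\gamma(\tau')+\gamma(\tau')\gamma(\tau)=2\tau\cdot\tau'.$$
Let $S:=\Lambda^*(TM\otimes\C)\subset M\times\Sigma$, with orthogonal projection $\Pi$. We call sections of $S$ spinors; no spin structure is involved. If $\tau$ is tangent, $\gamma(\tau)$ commutes with $\Pi$. If $\tau$ is normal, $\Pi\gamma(\tau)\Pi=0$. The Levi-Civita connection on $S$ is $D=\Pi d$, so $|d\lambda|^2=|D\lambda|^2+O(\epsilon^2)|\lambda|^2$.

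Write $\Dir:=\gamma_aD_a$ on $S$, and also on $S\otimes L$, where it is coupled to $\nabla$. For a section $\Psi=(\lambda,\chi)$ of $S\oplus(S\otimes L)$, put
$$\cD\Psi:=(-i\Dir\lambda+\bar u\chi,\ i\Dir\chi+u\lambda).$$
This operator is self-adjoint with domain $H^1$. Define
$$U:=u_\alpha\gamma_\alpha,\qquad U^*=\bar u_\alpha\gamma_\alpha,\qquad Z:=h+\tfrac i2\omega_{ab}\gamma_a\gamma_b.$$
Equations \eqref{EL}, together with $d\omega=0$ and $[\nabla_a,\nabla_b]=-i\omega_{ab}$, give
\begin{equation}\label{gold}
\gamma_aD_aZ+\bar uU=0,\qquad\gamma_aD_aU+uZ=0.
\end{equation}
Consequently, for constant $\sigma\in\Sigma$, the spinor $\Psi_\sigma:=(iZ\Pi\sigma,U\Pi\sigma)$ satisfies
\begin{equation}\label{goldest}
|\Psi_\sigma|\le Ce^{1/2}|\sigma|,\qquad|\cD\Psi_\sigma|\le C\epsilon\,e^{1/2}|\sigma|.
\end{equation}

In integrals against $G(x,y)$, a prime denotes evaluation at $y$, and unprimed quantities are evaluated at $x$. To $\chi$ we associate the two-point field
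$$\Xi(x,y):=U'\chi+U\chi'\in\Sigma\otimes L_x\otimes L_y.$$
The expressions $Q(\chi)$ and $[\chi]^2$ are summed over the components of $\chi$ in $\Sigma$.

\begin{prop}\label{ident}
For every $\Psi=(\lambda,\chi)\in H^1$, setting $\lambda_0:=\lambda-iG(U^*\chi)$, we have
$$\|\cD\Psi\|^2=Q(\chi)+\ang{\cL\lambda_0,\lambda_0}+\frac12\iint G(x,y)|\Xi(x,y)|^2+O(\epsilon^2)\|\Psi\|^2.$$
\end{prop}

\begin{proof}
The Weitzenb\"ock formula gives
\begin{equation}\label{weitz}
\|\cD\Psi\|^2=\ang{\cL\lambda,\lambda}-2\Re\ang{iU^*\chi,\lambda}+\ang{(H+Z)\chi,\chi}+O(\epsilon^2)\|\Psi\|^2.
\end{equation}
We first compare $Z$ with $G(U^*U)$. Note that $U^*U=|\nabla u|^2+\frac i2\psi_{ab}\gamma_a\gamma_b$. View $\omega$ as a function with values in $\Lambda^2\R^d$. Its componentwise Laplacian differs from $-\Delta_H\omega$ by an $O(\epsilon)$ term in $TM\wedge TM^\perp$ and an $O(\epsilon^2)$ term. So \eqref{Lh} yields
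$$\cL Z=U^*U+Z_1+O(\epsilon^2),\qquad Z_1=O(\epsilon),\qquad\Pi Z_1\Pi=0.$$
Since $|\Pi(x)-\Pi(y)|\le C\epsilon|x-y|$, Lemma \ref{green} gives
\begin{equation}\label{ZG}
\|Z-G(U^*U)\|_{C^1}\le C\epsilon,\qquad|\Pi(Z-G(U^*U))\Pi|\le C\epsilon^2.
\end{equation}

Completing the square in $\lambda$, we see that $\|\cD\Psi\|^2-\ang{\cL\lambda_0,\lambda_0}-Q(\chi)$ equals, up to $O(\epsilon^2)\|\Psi\|^2$,
$$\iint G(x,y)\Big(|U'\chi|^2+\chi^*\big(2u_\alpha\bar u'_\alpha-UU'^*\big)\chi'\Big).$$
The Clifford relation says that $2u_\alpha\bar u_\alpha'-UU'^*=U'^*U$. The integrand is therefore $G\,(U'\chi)^*\Xi$, and symmetrizing in $x$ and $y$ turns it into $\frac12G|\Xi|^2$.
\end{proof}

For the rest of this section we assume the hypotheses of Lemma \ref{stab}, and we set
$$\tn\Psi:=\|\Psi\|+R\|\cD\Psi\|.$$

\begin{cor}\label{basic}
If $\Psi=(\lambda,\chi)$ is supported in $B_R$, then
$$[\chi]+R\|\lambda_0\|_{H^1}+R\Big(\iint G|\Xi|^2\Big)^{1/2}+\|\Psi\|_{H^1}+R^{2/(n+2)}\|U\chi\|\le C\tn\Psi.$$
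\end{cor}

\begin{proof}
The first three terms are bounded by Proposition \ref{ident} and Lemma \ref{stab}, and the fourth by \eqref{weitz}. For the last one, identify nearby fibers of $L$ by parallel transport and write
$$2U\chi=\Xi-(U'-U)\chi-U(\chi'-\chi).$$
Averaging over $y\in B_\rho(x)$, with $\rho\le1$, gives $\|U\chi\|\le C(\rho+\rho^{-n/2}R^{-1})\tn\Psi$. Take $\rho=R^{-2/(n+2)}$.
\end{proof}

The second identity says that the commutator of $J$ with Clifford multiplication by the position vector is, to leading order, a pure gauge term.

\begin{prop}\label{twistor}
If $\Psi=(\lambda,\chi)$ is supported in $B_R$, then
$$\|\gamma_\alpha W_\alpha\chi+2iR\,\fg^*\lambda\|\le C\tn\Psi.$$
\end{prop}

\begin{proof}
Write $\simeq$ for equality up to terms of $L^2$ norm at most $CR^{-1}\tn\Psi$, and recall that $\epsilon\le R^{-1}$. For the local part of $J$,
$$\gamma_\alpha[H,x_\alpha]\chi\simeq-2\Dir\chi\simeq-2iu\lambda.$$
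Put $z:=y-x$. The nonlocal part contributes $N:=-\int G(x,y)\,2u_\alpha\bar u_\alpha'\,\gamma(z)\chi'\,dy$. By the Clifford relations,
$$2u_\alpha\bar u'_\alpha\,\gamma(z)=\gamma(z)U'^*U+2u_\alpha z_\alpha U'^*-U\gamma(z)U'^*.$$
By \eqref{comm} and Corollary \ref{basic},
$$\int G(x,y)z_\alpha U'^*\chi'\,dy\simeq2G\partial_\alpha G(U^*\chi)\simeq-2iG(\partial_\alpha\lambda).$$
Multiplying by $\gamma_\alpha$ and using $-i\Dir\lambda\simeq-\bar u\chi$, we also get $\int G\,\gamma(z)U'^*\chi'\simeq-2G(\bar u\chi)$. Therefore
$$N\simeq4iu_\alpha G(\partial_\alpha\lambda)-\int G(x,y)\big(\gamma(z)U'^*+2\bar u'\big)U\chi'\,dy.$$

Now substitute $U\chi'=\Xi-U'\chi$. The term containing $\Xi$ is $\simeq0$, by Cauchy--Schwarz, Lemma \ref{green} and Corollary \ref{basic}. The other term is $\chi$ multiplied by the matrix
$$\int G(x,y)\big(\gamma(z)U'^*U'+2\bar u'U'\big)\,dy=2G\big(\gamma_\alpha\partial_\alpha Z+\bar uU\big)+O(\epsilon)=O(\epsilon).$$
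Here we used \eqref{comm}, \eqref{ZG} and the first equation in \eqref{gold}. Altogether,
$$\gamma_\alpha[J,x_\alpha]\chi\simeq-2iu\lambda+4iu_\alpha G(\partial_\alpha\lambda)=-2i\fg^*\lambda.\qedhere$$
\end{proof}

For a unit vector $\tau$, let $\cI_\tau(\lambda,\chi):=(\gamma(\tau)\lambda,-\gamma(\tau)\chi)$. When both $\Psi$ and an approximation of $\cI_\tau\Psi$ are controlled, we can isolate $W_\tau\chi$.

\begin{cor}\label{isolate}
Let $\Psi=(\lambda,\chi)$ and $\Psi^\sharp=(\lambda^\sharp,\chi^\sharp)$ be supported in $B_R$. Suppose that $\tn\Psi,\tn{\Psi^\sharp}\le A$ and $\|\Psi^\sharp-\cI_\tau\Psi\|\le\eta A$, with $\eta>0$. Then, for all $v$ supported in $B_R$,
$$|\ang{W_\tau\chi,v}|\le CA\,(\|v\|+\eta[v]).$$
\end{cor}

\begin{proof}
Let $T:=\gamma_\alpha W_\alpha$ and $w:=\chi^\sharp+\gamma(\tau)\chi$, so that $\|w\|\le\eta A$ and $[w]\le CA$. Since $2W_\tau=\gamma(\tau)T+T\gamma(\tau)$, Proposition \ref{twistor} gives
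$$2W_\tau\chi=\gamma(\tau)T\chi-T\chi^\sharp+Tw=-2iR\,\fg^*(\gamma(\tau)\lambda-\lambda^\sharp)+Tw+O_{L^2}(A).$$
Pair this with $v$. The first term contributes at most $C\eta A[v]$, by \eqref{bracket}. For the second, use Lemma \ref{wron} with $t=\eta^{-1}$.
\end{proof}

\section{Stable solutions near a union of half-planes}\label{junc}

Let $n\ge3$, and write $\R^n=\R^3\times\R^{n-3}\subset\R^d$. We call $\{0\}\times\R^{n-3}$ the \emph{axis}. Let $P_1,\dots,P_q\in\R^3$ be distinct unit vectors, and let
$$\bC=\sum_{j=1}^qm_j|\mathbf H_j|,\qquad\mathbf H_j:=\R_{\ge0}P_j\times\R^{n-3},\qquad m_j\in\{1,2,\dots\}.$$

Consider a sequence of dilated solutions as in Section \ref{secvar}, with radii $R\to\infty$ such that $\epsilon R\to0$. We omit the index of the sequence. We say that it \emph{converges to $\bC$} if $T_0M\to\R^n$ and the following holds. The energy density $e$ and the stress-energy tensor
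$$T_\epsilon(\tau,\tau):=e|\pi\tau|^2-2|u_\tau|^2-2|\iota_{\pi\tau}\omega|^2,$$
viewed as measures, pushed forward by $\xi=x/R$ and divided by $2\pi R^{n-2}$, converge respectively to $\|\bC\|$ and to the tangent projection of $\bC$ times $\|\bC\|$.

\begin{thm}\label{key}
If the solutions converge to $\bC$ and are stable in $B_{2R}$, then the measure $\sum_jm_j\delta_{P_j}$ is invariant under the antipodal map. In other words, $\bC$ is a sum of planes.
\end{thm}

\subsection{Preliminary observations}
For the rest of this section, all $L^2$ products are multiplied by $R^{2-n}$. This does not affect the estimates of Section \ref{dirac}, which are homogeneous.

Let $p$ be the component of $\xi\in\R^d$ orthogonal to the axis. Fix functions $\vartheta_j(p)\in[0,1]$, homogeneous of degree zero and smooth for $p\ne0$. We take them supported in narrow disjoint cones around the $P_j$, with $\vartheta_j=1$ on an open cone $\cC_j$ containing $\mathbf H_j$ minus the axis. Set
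$$\varrho:=\sum_j\vartheta_j\,(p\cdot P_j)+\Big(1-\sum_j\vartheta_j\Big)|p|.$$
This function is comparable to $|p|$, and it equals $\xi\cdot P_j$ on $\cC_j$.

The convergence of the stress-energy tensors, and the fact that $\|\bC\|$ gives no mass to the axis, imply
\begin{equation}\label{tilt}
R^{2-n}\int_{B_{3R}}\vartheta_j\big(|u_\tau|^2+|\iota_{\pi\tau}\omega|^2\big)\to0\qquad\text{for }\tau\text{ tangent to }\mathbf H_j.
\end{equation}

Next, let $f$ be a continuous function vanishing on $\spt\|\bC\|\cap\{|\xi|\le1\}$. We claim that
\begin{equation}\label{vacuum}
\|f\Phi\|\le o(1)\tn\Phi\qquad\text{uniformly for }\Phi\text{ supported in }B_R.
\end{equation}
By uniform approximation we may assume that $f$ is smooth and vanishes near that set. By \eqref{ptwise} and \eqref{mono}, we then have $e\to0$ uniformly on the support of $f\Phi$. So \eqref{weitz} gives $\frac12\|f\Phi\|\le\|\cD(f\Phi)\|\le C_fR^{-1}\tn\Phi$, as claimed.

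Fix $\zeta\in C_c^\infty(\{|\xi|<\frac12\})$ with $\zeta(0)=1$, and let $S_0:=\Lambda^*\C^n$. To a tuple $\boldsymbol\sigma=(\sigma_j)\in S_0^q$ we associate the field
$$\Psi[\boldsymbol\sigma]:=\zeta\sum_j\vartheta_j\Psi_{\sigma_j}.$$
It is bounded in $L^2$, but in general it is discontinuous along the axis. The anticommutator of $\gamma(\tau)$ with $U$ is $2u_\tau$, and its commutator with $Z$ is $O(|\iota_{\pi\tau}\omega|)$. Also, $\Pi$ converges uniformly on $B_R$ to the projection onto $S_0$. So \eqref{tilt} gives
\begin{equation}\label{flip}
\|\zeta\vartheta_j(\Psi_{\gamma(\tau)\sigma}-\cI_\tau\Psi_\sigma)\|\to0\qquad\text{for }\sigma\in S_0\text{ and }\tau\text{ tangent to }\mathbf H_j.
\end{equation}

Let $K:=1+UG^2U^*$, where $G^2=G\circ G$. The next lemma collects four identities which hold exactly for planar vortices.

\begin{lem}\label{planar}
Suppose that $\Psi=(\lambda,\chi)$ satisfies $\|\Psi-\Psi[\boldsymbol\sigma]\|\to0$. Fix $j$, write $P:=P_j$, and let $f\in C_c(\cC_j\cap\{|\xi|<2\})$. Let $\tau\in\R^d$ be orthogonal to $\mathbf H_j$, and let $\nu\in\R^3$ be orthogonal to $P$. Then $\|fA\|\to0$ when $A$ is any of the fields
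$$W_{PP}\chi+K\chi,\qquad W_{P\tau}\chi,\qquad[x_P,\fg^*]G(U^*\chi),\qquad U^*\gamma(\nu)\gamma(P)K\chi.$$
\end{lem}

\begin{proof}
The operators involved are uniformly bounded on $L^2$, so we may assume $\Psi=\Psi[\boldsymbol\sigma]$. Then $|A|\le C|\nabla u|$ by Lemma \ref{green}. By \eqref{L1}, the set $\{|A|\le t\}$ contributes at most $Ct$ to $\|fA\|^2$. It therefore suffices to show that, for each $t>0$, the set where $f\ne0$ and $|A|>t$ has volume $o(R^{n-2})$.

Suppose this fails along a subsequence. By \eqref{tilt} and Fubini's theorem, we can choose points of this set such that the integral of $|u_{\tau'}|^2+|\iota_{\pi\tau'}\omega|^2$ over every fixed ball around them tends to zero, for all $\tau'$ tangent to $\mathbf H_j$. Around these points the solutions subconverge, up to gauge, to an entire solution which is invariant along $\mathbf H_j$. By \eqref{mono} it comes from a planar solution of finite energy. By Taubes's theorem \cite[Chapter III]{JT}, we have $u_2=\pm iu_1$ in coordinates on the normal plane, with a fixed sign. Thus
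$$U=u_1\gamma_+,\qquad U^*=\bar u_1\gamma_-,\qquad\text{where }\gamma_+:=\gamma_1\pm i\gamma_2,\quad\gamma_-:=\gamma_+^*,\quad\gamma_+^2=\gamma_-^2=0.$$

By Lemma \ref{green} and \eqref{comm}, $A$ converges to the corresponding field for the limit solution, with $\chi=U\sigma$ for some constant $\sigma$. We check that this field vanishes, which is a contradiction. In the limit $u_P=0$, and $\partial_P$ commutes with $G$ and annihilates the functions $\bar u_\alpha\chi$. By \eqref{comm}, on such functions
$$[G,x_P]=0,\qquad[[G,x_P],x_\tau]=0,\qquad[[G,x_P],x_P]=2G^2.$$
So the second field vanishes. So does the third, because $[x_P,\fg^*]=2u_\alpha[G,x_P]\partial_\alpha+2u_PG$.

Since $U(x)\chi(y)=0$ for all $x,y$, the Clifford relation gives $2u_\alpha G^2(\bar u_\alpha\chi)=UG^2(U^*\chi)$. Hence the first field vanishes. Finally, $\gamma(P)K\chi$ takes values in the range of $\gamma_+$, while $\gamma(\nu)$ is a combination of $\gamma_+$ and $\gamma_-$. Thus $\gamma_-\gamma(\nu)\gamma_+=0$, and the fourth field vanishes.
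\end{proof}

\subsection{Admissible tuples}

\begin{definition}
A tuple $\boldsymbol\sigma\in S_0^q$ is \emph{admissible} if there is a sequence of spinors $\Psi\in H^1$, supported in $B_R$, such that $\tn\Psi$ is bounded and $\|\Psi-\Psi[\boldsymbol\sigma]\|\to0$.
\end{definition}

Admissible tuples form a vector space. It contains the constant tuples $(\sigma,\dots,\sigma)$, for which we can take $\Psi=\zeta\Psi_\sigma$ by \eqref{goldest}. We will produce more of them by duality.

\begin{lem}\label{dual}
Suppose that, uniformly for $\Phi$ supported in $B_R$,
$$|\ang{\Psi[\boldsymbol\sigma],R\cD\Phi}|\le C\|\Phi\|+o(1)\tn\Phi.$$
Then $\boldsymbol\sigma$ is admissible.
\end{lem}

\begin{proof}
Let $\tilde\zeta$ be a fixed cutoff, supported in $\{|\xi|<1\}$ and equal to $1$ near $\spt\zeta$. Replacing $\Phi$ with $\tilde\zeta\Phi$, we see that the hypothesis holds for all $\Phi\in H^1$.

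Write $\Psi_0:=\Psi[\boldsymbol\sigma]$ and $\mathcal T:=R\cD$. Let $t\to0$ be a positive sequence bounding the $o(1)$ term, and set $\Psi_t:=(1+t^2\mathcal T^2)^{-1}\Psi_0$ and $a:=\ang{\Psi_0,\mathcal T^2\Psi_t}$. By the spectral theorem,
$$\|\mathcal T\Psi_t\|^2\le a,\qquad t^2\|\mathcal T^2\Psi_t\|^2\le a.$$
The hypothesis with $\Phi=\mathcal T\Psi_t$ gives $a\le C\sqrt a$. So $\|\mathcal T\Psi_t\|\le C$ and $\|\Psi_0-\Psi_t\|=t^2\|\mathcal T^2\Psi_t\|\le Ct$. The sequence $\tilde\zeta\Psi_t$ has the required properties.
\end{proof}

For $\nu\in\R^3$, define a linear map on $S_0^q$ by
$$(\mathbf t_\nu\boldsymbol\sigma)_j:=(\nu\cdot P_j)\,\gamma(P_j)\sigma_j.$$

\begin{prop}\label{closure}
Suppose that $\boldsymbol\sigma$ is admissible, and that $\gamma(\tau)\boldsymbol\sigma:=(\gamma(\tau)\sigma_j)_j$ is admissible for every $\tau$ in the axis. Then $\mathbf t_\nu\boldsymbol\sigma$ is admissible for every $\nu\in\R^3$.
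\end{prop}

We first explain how this implies the theorem. For small $\delta>0$, let $\theta:\R\to[0,1]$ be smooth, with $\theta=1$ on $(-\infty,\delta]$, $\theta=0$ on $[2\delta,\infty)$ and $|\theta'|\le2/\delta$. We write $\theta,\theta',\theta''$ also for the compositions with $\varrho$. If $\|\Psi-\Psi[\boldsymbol\sigma]\|\to0$, then \eqref{goldest} and the convergence of the energy give
\begin{equation}\label{slab}
\|\theta\Psi\|\le C\sqrt\delta+o(1).
\end{equation}
Moreover, on $\cC_j\cap\{|\xi|\le1\}$ we have
\begin{equation}\label{Dtheta}
R[\cD,\theta]=-i\theta'\cI_{P_j}+o(1).
\end{equation}
Here and below, $o(1)$ refers to the limit along the sequence with $\delta$ fixed.

\begin{proof}[Proof of Theorem \ref{key}]
For $\tau$ in the axis, $\gamma(\tau)$ anticommutes with each $\mathbf t_\nu$ and preserves the constant tuples. By Proposition \ref{closure} and induction on the number of factors, any product of the maps $\mathbf t_\nu$ sends constant tuples to admissible ones. Since $\gamma(P_j)^2=1$, the tuple
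$$\sigma_j=F(P_j)\gamma(P_j)\sigma$$
is admissible for every odd polynomial $F$ on $\R^3$ and every $\sigma\in S_0$.

Let $\Psi$ be a corresponding sequence, and let $\Phi:=\zeta\Psi_\sigma$. By \eqref{slab},
$$\ang{\Psi,R[\cD,\theta]\Phi}=\ang{R\cD\Psi,\theta\Phi}-\ang{\theta\Psi,R\cD\Phi}=O(\sqrt\delta)+o(1).$$
By \eqref{flip} and \eqref{Dtheta}, the left side equals $i\sum_jF(P_j)\ang{\theta'\vartheta_j\Phi,\Phi}+o(1)$. Now sum over an orthonormal basis of $S_0$. The trace of $Z^2+U^*U$ on $S$ is $2^ne$, so in the limit we obtain
$$\Big|\sum_jm_jF(P_j)\int_{\mathbf H_j}\theta'\zeta^2\,d\mathcal H^{n-2}\Big|\le C_F\sqrt\delta.$$
As $\delta\to0$, each integral tends to minus the integral of $\zeta^2$ over the axis, which is nonzero. Hence $\sum_jm_jF(P_j)=0$ for every odd polynomial $F$, and the theorem follows.
\end{proof}

\subsection{Proof of Proposition \ref{closure}}
Let $\Psi=(\lambda,\chi)$ be a sequence showing that $\boldsymbol\sigma$ is admissible. We will verify the hypothesis of Lemma \ref{dual} for $\Psi^1:=\Psi[\mathbf t_\nu\boldsymbol\sigma]$. Let $\Phi=(\kappa,\varphi)$ be supported in $B_R$. For numbers depending on $\Phi$, we write $a\approx b$ if
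$$|a-b|\le C\|\Phi\|+\big(C\sqrt\delta+o(1)\big)\tn\Phi,$$
where $C$ is \emph{independent of $\delta$}, and both $C$ and $o(1)$ are independent of $\Phi$. It suffices to prove that $\ang{\Psi^1,R\cD\Phi}\approx0$, since we can then let $\delta\to0$ slowly along the sequence.

The open set $\mathcal N:=\{\varrho<\delta\}\cup\bigcup_j\cC_j$ contains $\spt\|\bC\|$. Choose a cutoff $\beta\in C_c^\infty(\mathcal N\cap\{|\xi|<2\})$, with values in $[0,1]$, equal to $1$ near $\spt\|\bC\|\cap\{|\xi|\le1\}$. By \eqref{vacuum} we have $\tn{\beta\Phi}\le(1+o(1))\tn\Phi$. Also, $\Psi^1\to0$ in $L^2$ on the support of $1-\beta$. So we may assume that $\Phi$ is supported in $\spt\beta$. On this set we can write $\theta'=\sum_jf_j$, with $f_j\in C_c^\infty(\cC_j\cap\{|\xi|<2\})$.

\smallskip
\emph{Step 1: reduction to a flux.} By \eqref{slab}, $\ang{\theta\Psi^1,R\cD\Phi}\approx0$. On each $\cC_j$ we have $|R\cD\Psi^1|\le Ce^{1/2}$, by \eqref{goldest}. Integrating by parts, and using \eqref{Dtheta} and \eqref{flip}, we get
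$$\ang{\Psi^1,R\cD\Phi}\approx\ang{\Psi^1,R[\cD,\theta]\Phi}\approx i\sum_j(\nu\cdot P_j)\ang{f_j\Psi,\Phi}.$$
By Corollary \ref{basic}, we may replace $\lambda$ with $iG(U^*\chi)$ and $\kappa$ with $iG(U^*\varphi)$. Since $[G,f_j]=O(R^{-1})$ for fixed $\delta$, it remains to prove that
\begin{equation}\label{goal}
\sum_j(\nu\cdot P_j)\ang{f_jK\chi,\varphi}\approx0.
\end{equation}

\smallskip
\emph{Step 2: a small commutator.} Let $\Theta(s):=\int_0^st\,\theta'(t)\,dt$, and consider the smooth vector field on $\R^d$
$$Y:=\theta(\varrho)\,p-\Theta(\varrho)\sum_j\vartheta_jP_j.$$
It satisfies $|Y|\le C\delta$ and $|DY|\le C$, and its higher derivatives are bounded in terms of $\delta$. On $\{\varrho<\delta\}$ it equals $p$.

On $\cC_j$, write $p=sP_j+z$, with $z$ orthogonal to $\mathbf H_j$. There $Y$ is affine in $z$, and for $\tau$ orthogonal to $\mathbf H_j$ its Euclidean derivatives are
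\begin{equation}\label{DY}
Y_s=\theta P_j+\theta'z,\qquad Y_\tau=\theta\tau,\qquad Y_{ss}=\theta'P_j+\theta''z,\qquad Y_{s\tau}=\theta'\tau.
\end{equation}
In particular, $DY=0$ on $\spt\|\bC\|\cap\{\varrho\ge2\delta\}$. So each component $Y^\alpha$ of $Y$ satisfies
$$\tn{Y^\alpha\Psi}\le C\sqrt\delta+o(1),\qquad\tn{Y^\alpha\Phi}\le C\|\Phi\|+C\delta\tn\Phi.$$

Set $v:=\gamma(\nu)\varphi$. The Cauchy--Schwarz inequality for the positive form $[\,\cdot\,]^2$ gives
$$\big|\ang{R^2[J,\gamma(Y)]\chi,v}\big|\le[\gamma(Y)\chi]\,[v]+[\chi]\,[\gamma(Y)v].$$
Applying Corollary \ref{basic} to $\Psi$, $\Phi$, $Y^\alpha\Psi$ and $Y^\alpha\Phi$, we conclude that
\begin{equation}\label{small}
\ang{R^2[J,\gamma(Y)]\chi,v}\approx0.
\end{equation}

\smallskip
\emph{Step 3: expansion of the commutator.} Let $T_\perp$ be the part of $\gamma_\alpha W_\alpha$ in which $\alpha$ runs only over the directions orthogonal to the axis. By \eqref{taylor} and \eqref{DY}, up to an error $O(R^{-1})$ in $L^2$, the field $R^2[J,\gamma(Y)]\chi$ equals $\theta T_\perp\chi$ on $\{\varrho<\delta\}$. On $\cC_j$, with $P=P_j$, it equals
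\begin{equation}\label{expand}
\theta T_\perp\chi+\theta'\gamma(z)W_P\chi+\big(\theta'\gamma(P)+\theta''\gamma(z)\big)W_{PP}\chi+2\theta'\sum_\tau\gamma(\tau)W_{P\tau}\chi.
\end{equation}
The last sum runs over an orthonormal basis of the vectors orthogonal to $\mathbf H_j$. We pair each term with $v$.

Consider the first term. If $\tau$ is a unit vector in the axis, then $\gamma(\tau)\boldsymbol\sigma$ is admissible. By \eqref{flip}, Corollary \ref{isolate} applies to $\Psi$, with $\eta\to0$ and with $A$ independent of $\delta$. As $[\theta v]\le C_\delta\tn\Phi$, it gives $\ang{W_\tau\chi,\gamma(\tau)\theta v}\approx0$. Hence, by Proposition \ref{twistor},
$$\ang{\theta T_\perp\chi,v}\approx\ang{\gamma_\alpha W_\alpha\chi,\theta v}\approx-2i\ang{\theta\lambda,R\fg v}-2i\ang{R[\theta,\fg^*]\lambda,v}.$$
The first pairing on the right is $\approx0$, by \eqref{slab} and \eqref{bracket}. For the second, Taylor's formula in the kernel of $G$ and Corollary \ref{basic} show that, on $\spt\beta$,
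$$R[\theta,\fg^*]\lambda=i\sum_jf_j\,[x_{P_j},\fg^*]G(U^*\chi)+O_{L^2}(C_\delta R^{-1}).$$
This tends to zero in $L^2$, by Lemma \ref{planar}. Thus $\ang{\theta T_\perp\chi,v}\approx0$.

For the second term in \eqref{expand}, let $v_j:=f_j\gamma(z)v$. Then $[v_j]\le C_\delta\tn\Phi$. Since $z$ vanishes on $\mathbf H_j$, we also have $\|v_j\|\le o(1)\tn\Phi$, by \eqref{vacuum}. Choose $\beta_j\in C_c^\infty(\cC_j)$ equal to $1$ near $\spt f_j$. By \eqref{flip}, Corollary \ref{isolate} applies to the pair $\beta_j\Psi$ and $\beta_j\zeta\Psi_{\gamma(P_j)\sigma_j}$, with $\tau=P_j$, $\eta\to0$ and $A\le C_\delta$. This gives $\ang{W_{P_j}(\beta_j\chi),v_j}\approx0$. The contribution of $(1-\beta_j)\chi$ is exponentially small in $R$, by Lemma \ref{green}. So the second term is negligible as well.

The term containing $\theta''\gamma(z)$ is negligible by \eqref{vacuum}. By Lemma \ref{planar}, we may discard $W_{P\tau}\chi$ and replace $W_{PP}\chi$ with $-K\chi$. Therefore \eqref{small} becomes
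\begin{equation}\label{almost}
\sum_j\ang{f_j\,\gamma(\nu)\gamma(P_j)K\chi,\varphi}\approx0.
\end{equation}

\smallskip
\emph{Step 4: the normal component of $\nu$.} Write $\nu=(\nu\cdot P_j)P_j+\nu_j$. To pass from \eqref{almost} to \eqref{goal}, we must show that
$$\ang{w_j,\varphi}\approx0,\qquad\text{where }w_j:=f_j\,\gamma(\nu_j)\gamma(P_j)K\chi.$$
For this we may replace $\Psi$ with $\Psi[\boldsymbol\sigma]$, so that $|w_j|\le C_\delta|\nabla u|$.

Fix $t>0$. By \eqref{L1}, the set $\{|\nabla u|\le t\}$ contributes at most $C_\delta\sqrt t\,\|\varphi\|$ to the pairing. On its complement we use the identity $UU^*+U^*U=2|\nabla u|^2$, which bounds the contribution by
$$\frac1{2t^2}\big(\|Uw_j\|\,\|U\varphi\|+\|U^*w_j\|\,\|U^*\varphi\|\big).$$
Here $\|U\varphi\|\le o(1)\tn\Phi$ by Corollary \ref{basic}, and $\|U^*w_j\|\to0$ by Lemma \ref{planar}. Since $t$ is arbitrary, $|\ang{w_j,\varphi}|\le o(1)\tn\Phi$. This proves \eqref{goal}, and with it the proposition.\qed

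\section{The structure of the energy concentration varifold}\label{proofs}

\begin{proof}[Proof of Theorem \ref{main}]
(i) Let $\bC$ be a blow-up limit of $V$ at points $p_k$ and scales $r_k\to0$, and suppose that it is a sum of half-planes with common boundary. The energy measures and the stress-energy tensors converge to those of $V$, up to the factor $2\pi$ \cite[Section 6.1]{PS}. A diagonal choice of $\epsilon_k$, with $R_k:=r_k/\epsilon_k\to\infty$, therefore gives a sequence converging to $\bC$ in the sense of Section \ref{junc}.

Since $n\ge4$, the axis contains $I+1$ points at mutual distance greater than $6$. Consider the balls of radius $3R_k$ around the corresponding points of the dilated manifolds. They are disjoint, and variations with disjoint supports are orthogonal for the second variation. So, along a subsequence, the solutions are stable in one of these balls. Moving the origin to its center does not change $\bC$. Theorem \ref{key} then shows that $\bC$ is a sum of planes.

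(ii) Write the cone as $\bC_0\times\R^{n-4}$. The link of $\bC_0$ is a stationary integral one-varifold in $S^3$, and hence a finite geodesic net \cite{AA}. At a vertex of the net, the tangent cone of $\bC_0\times\R^{n-4}$ is a sum of half-planes with common boundary. By a diagonal argument it is also a blow-up limit of $V$. By (i), each arc of the net continues through the vertex along the same great circle, with the same multiplicity. So the link is a sum of great circles.

(iii) The points at which no tangent cone is invariant along an $(n-4)$-dimensional subspace form the stratum $\mathcal S^{n-5}$ of $V$. By \cite{NV} it is countably $(n-5)$-rectifiable, and it is empty if $n=4$. At every other point, (ii) applies.
\end{proof}

When $n=3$ and the solutions are stable, the proof of (i) recovers the theorem of \cite{BGH} on geodesic limits.

\begin{proof}[Proof of Theorem \ref{holo}]
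Dilate by $\epsilon^{-1}$ and let $R:=r/\epsilon$. Take a cutoff $\zeta$, supported in $B_{2R}$ and equal to $1$ on $B_{3R/2}$, with $|d\zeta|\le C/R$. For $\Psi=\zeta\Psi_\sigma$, the Clifford relation gives
$$\Xi=2\zeta\,u_\alpha u'_\alpha\,\Pi\sigma+UU'(\zeta'\Pi'-\zeta\Pi)\sigma.$$
We apply Corollary \ref{basic} at radius $2R$ and sum over an orthonormal basis of $\Sigma$. With \eqref{goldest}, \eqref{mono} and Lemma \ref{green}, this yields
\begin{equation}\label{isotropy}
\int_{B_{3R/2}}\int_MG(x,y)\,|u_\alpha(x)u_\alpha(y)|^2\,dy\,dx\le CR^{n-4}.
\end{equation}
Given $\rho$, call $x\in B_R$ \emph{good} if the integral of $|u_\alpha u'_\alpha|^2$ over $B_\rho(x)\times B_\rho(x)$ is at most $1/\rho$. By \eqref{isotropy} and Fubini's theorem, the remaining points have volume at most $C_\rho R^{n-4}$; this is trivial if $R\le2\rho$. Scaling back, their volume is at most $C_\rho\epsilon^4r^{n-4}$.

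It remains to show that good points have the stated property when $\rho$ is large and $\epsilon$ is small. By compactness, it suffices to consider an entire limit solution with $u_\alpha(x)u_\alpha(y)=0$ for all $x,y$, and to show that it is a holomorphic vortex. The values of $\nabla u$ span an isotropic subspace of $\C^n$. Such a subspace consists of the $(1,0)$-forms on $\C^l$, for some orthogonal splitting $\R^n=\C^l\times\R^{n-2l}$. Hence $\psi$ is a $(1,1)$-form in the directions of $\C^l$, and its contraction with the K\"ahler form is $|\nabla u|^2$. By \eqref{Lh} and the uniqueness in Lemma \ref{green}, $\omega$ is also a $(1,1)$-form in these directions, with contraction $h$. These are Bradlow's equations, together with invariance along $\R^{n-2l}$.
\end{proof}

\section{Examples from min-max}\label{minmax}

We return to the original metric, and take $L$ to be trivial. In \cite[Section 7.1]{PS}, the energy is studied on the Banach space $X$ of pairs $(u,A)$ with $u\in W^{1,2}\cap L^p$, $A\in W^{1,2}$ and $d^*A=0$. Here $p>n$, and the potential is modified to equal $|u|^p$ for large $|u|$. On this space $E_\epsilon$ is of class $C^2$.

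Let $c_\epsilon$ be the min-max value over maps from the closed disk to $X$ which send each $w\in S^1$ to the constant pair $(w,0)$. It is shown there that $C^{-1}\le c_\epsilon\le C$ for small $\epsilon$. It is also shown that the Palais--Smale condition holds, up to harmonic changes of gauge. We add the expected index bound.

\begin{prop}\label{index}
The value $c_\epsilon$ is attained by a critical point of Morse index at most two.
\end{prop}

\begin{proof}
Let $A^h$ be the harmonic part of $A$, and set $E^s:=E_\epsilon+s\|A^h\|^2$ for $s>0$. The sublevel sets of $E^s$ are bounded in $X$. Choose increasing finite-dimensional subspaces $X_l\subset X$, containing the constant pairs, with dense union. On $X_l$, the corresponding min-max value of $E^s$ is attained at a critical point $x_l$ of index at most two \cite{Gho}. Since each competing family is compact, these values converge to the min-max value $c^s$ of $E^s$ on $X$, and $c^s\to c_\epsilon$ as $s\to0$.

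Let $x^s$ be a weak subsequential limit of the $x_l$. Approximating $x^s$ strongly by elements of $X_l$, we find
$$\big(dE^s(x_l)-dE^s(x^s)\big)[x_l-x^s]\to0.$$
The computation which concludes the proof of the Palais--Smale condition in \cite{PS} then gives $x_l\to x^s$ strongly. So $x^s$ is critical for $E^s$, at level $c^s$. Its index is at most two, since a three-dimensional negative subspace could be approximated in $X_l$.

As $s\to0$, the quantity $s\|A^h\|^2$ stays bounded at $x^s$, so $dE_\epsilon(x^s)\to0$. After harmonic changes of gauge, a subsequence converges strongly to a critical point of $E_\epsilon$ at level $c_\epsilon$. These changes of gauge do not affect the variations of $A$, and the Hessian of the penalty tends to zero. Hence the limit has index at most two in $X$. Every variation is gauge equivalent to one with co-closed one-form, so this is its Morse index.
\end{proof}

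\begin{proof}[Proof of Theorem \ref{exist}]
The critical points of Proposition \ref{index} are smooth and satisfy $|u|\le1$, as in \cite{PS}. Their energies lie between $C^{-1}$ and $C$. By \cite[Theorem 1.1]{PS}, a subsequence concentrates on a nonzero stationary integral $(n-2)$-varifold, to which Theorem \ref{main} applies.
\end{proof}

\end{document}
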